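\documentclass[reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\En{\mathcal{E}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Sym}{Sym}

\title{On the distribution of volumes of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of J{\o}rgensen and Thurston, the volumes of hyperbolic 3-manifolds form a well ordered set. We determine how densely this set fills the line near a large number $V$. For every $r>0$ we find a volume within $V^{-cV}$ of $V$ that is shared by at least $V^{cV}$ closed hyperbolic 3-manifolds of injectivity radius at least $r$. Both estimates are optimal apart from the value of $c=c(r)>0$. In particular, these manifolds have $V^{\Theta(V)}$ different volumes below $V$, and the closed hyperbolic 3-manifolds with at most $t$ tetrahedra have $t^{\Theta(t)}$ different volumes. With no condition on the injectivity radius, we show that the largest gap between volumes in $[V,V+1]$ has length $\exp(-e^{\Theta(V)})$.
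\end{abstract}

\maketitle

\section{Introduction}

Let $N(v)$ be the number of complete orientable hyperbolic 3-manifolds of volume $v$. J{\o}rgensen and Thurston (see \cite{Th}, \cite{Gr}) proved that $N(v)$ is always finite, and that the set of $v$ with $N(v)>0$ is closed and well ordered. Two quantitative problems arise from this: to find how many manifolds can share a volume, and to find how many volumes there are. This paper is mainly about the second.

The first problem has received most of the attention. Wielenberg \cite{Wie} showed that $N$ is unbounded. Hodgson and Masai \cite{HM} found infinitely many $v$ with $N(v)=1$, as well as exponentially large families of link complements of equal volume. Millichap \cite{Mi} obtained factorially large families of knot complements, and Jeon and Oh \cite{JO} gave upper bounds for Dehn fillings of a 1-cusped manifold. The census data plotted in \cite{HM} show a great many different volumes, most of them occurring only a few times, together with a few sharp peaks. One would like to know what becomes of this picture when the volume is large.

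To obtain a finite count, let $N_r(v)$ be the number of closed orientable hyperbolic 3-manifolds of volume $v$ and injectivity radius at least $r$. The arguments of Burger-Gelander-Lubotzky-Mozes \cite{BGLM} give
\begin{equation}\label{count}
V^{cV}\le \sum_{v\le V}N_r(v)\le V^{CV}
\end{equation}
for large $V$, where $c,C>0$ depend on $r$. However, the usual sources of large families produce very few volumes. The covers of one manifold have $O(V)$ volumes below $V$, and manifolds assembled from finitely many rigid pieces have polynomially many. It follows from the work of Belolipetsky-Gelander-Lubotzky-Shalev \cite[Theorem 1.6]{BGLS} that all the arithmetic manifolds together have at most $V^{O((\log V)^\epsilon)}$. So (\ref{count}) leaves open the possibility that the superexponential growth is entirely an effect of multiplicity.

\medskip
Our main result (Theorem \ref{main}) rules this out. It shows that for every $r>0$ and {\em every} large real number $V$ there is a volume $v$ with
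$$|v-V|\le V^{-cV}\quad\text{and}\quad N_r(v)\ge V^{cV}.$$
By (\ref{count}), only the constant $c$ can be improved in either inequality. Thus the number of distinct volumes grows at the same superexponential rate as the number of manifolds, up to the constant in the exponent, and so does the number of superexponentially high peaks. The number of volumes in a census of the closed manifolds with at most $t$ tetrahedra is likewise $t^{\Theta(t)}$ (Corollary \ref{distinct}). We have not found an earlier superexponential lower bound for either number of volumes.

To prove Theorem \ref{main} we must control about $n\log n$ digits of the volume using $n$ pieces of bounded size. The choice of the pieces carries only $O(n)$ bits, so the information has to lie in the pattern of the gluing. We glue polyhedra along quadrilateral faces, each of which has one degree of freedom. The volume is then the maximum of a concave function, and the polyhedra behave like a slightly nonlinear electrical network. In a balanced Wheatstone bridge no signal passes from one end to the other. The fourth order terms of the volume allow us to unbalance such a bridge very slightly, so that a bounded number of polyhedra reduces a signal by a power of $n$. A row of $n$ bridges gives $n$ widely separated scales. At each scale we correct the volume by connecting the bridge to suitable entries of a common table of ``digits''. A symmetry prevents the larger signals from leaking through the table to the smaller ones.

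\medskip
Our second result (Theorem \ref{gaps}) concerns the set of all volumes. If $g(V)$ is the length of its largest gap in $[V,V+1]$, then
$$\exp(-e^{CV})\le g(V)\le \exp(-e^{cV}).$$
The proof uses Dehn filling and drilling, and is much shorter. Neither theorem gives an upper bound for $N(v)$ when arbitrarily short geodesics are allowed, and we make no attempt to match the constants $c$ and $C$.

\medskip
Several of our tools come from earlier work. Our basic polyhedron is a deformation of one of the unions of octahedra used in \cite{HM}. Finding a hyperbolic structure by maximizing volume is the method of Casson and Rivin \cite{Ri}, and quadrilaterals serve as one-dimensional moduli in the work of Brooks \cite{Bro}. The use of rigid surfaces to separate parts of a manifold goes back to Adams \cite{Ad1} and Neumann-Reid \cite{NR}. Saving a logarithm by sharing a table of digits is the idea of Brauer's addition chains \cite{Bra}. Our covering argument borrows a device from Herwig-Lascar \cite{HL}.

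\medskip
The paper is arranged as follows. In section \ref{sec.block} we construct the polyhedra and expand their volume to fourth order. In section \ref{sec.net} we glue them into reflection orbifolds, and find manifold covers of a fixed degree with large injectivity radius. Sections \ref{sec.bridge} and \ref{sec.tree} describe the bridges and the table of digits, and in section \ref{sec.main} we combine these to prove Theorem \ref{main}. Section \ref{sec.gaps} treats the set of all volumes, and section \ref{sec.open} lists some problems that remain.

We write $a\asymp b$ if $a/b$ lies between two positive constants.

\section{A deformation of two ideal octahedra}\label{sec.block}

In this section $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$.

Glue two regular ideal octahedra along a face $p_1p_2p_3$. Let $t_k$ and $t_k'$ be the vertices opposite $p_k$ in the upper and the lower octahedron. The union $P_0$ is a right-angled ideal polyhedron with nine vertices and eleven faces. Six faces are {\em white}:
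$$A_i=p_it_jt_k,\qquad B_i=p_it_j't_k'.$$
The other five are {\em shaded}: the {\em top} $t_1t_2t_3$, the {\em bottom} $t_1't_2't_3'$, and three quadrilaterals $\Pi_k=p_it_kp_jt_k'$, which we call {\em ports}. Two white faces and two shaded faces meet at each vertex.

We deform $P_0$ as follows. Each vertex $w$ is replaced by an edge between its two white faces, with a small dihedral angle $\theta_w$. The top and bottom remain perpendicular to their neighbours. The port $\Pi_k$ makes the angle $\pi/2+x_k$ with $A_j$ and $B_i$, and the angle $\pi/2-x_k$ with $A_i$ and $B_j$. Put $\xi_w=\cos\theta_w$. The parameters $(\xi,x)\in\R^9\times\R^3$ prescribe 27 inner products between the outward unit normals of the faces in $\R^{3,1}$.

\begin{lem}\label{exist}
For $(\xi,x)$ near $(\mathbf 1,0)$ there are unit vectors with these inner products close to the normals of $P_0$. They are unique up to isometry and depend analytically on $(\xi,x)$. If all $\xi_w<1$, they define a compact polyhedron $P(\xi,x)$ of the type just described.
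\end{lem}

\begin{proof}
Up to isometry, the six white normals vary in a manifold of dimension 12. They determine the shaded normals. This is clear for the top and bottom. The normal of $\Pi_k$ must be orthogonal to the four sums of consecutive white normals around $\Pi_k$, and these sums span a space of dimension 3. So $(\xi,x)$ is an analytic function of the white normals, and we must show that it is a local coordinate system.

List the white normals in the order $A_1,A_2,A_3,B_1,B_2,B_3$. Each of them, together with the earlier ones with which it shares a vertex, forms a linearly independent set. Hence the nine $\xi_w$ have independent differentials, and $\xi=\mathbf 1$ defines a smooth 3-manifold $Y$.

On $Y$, the sum of the two white normals at $w$ is a null vector orthogonal to all four normals at $w$. So the points of $Y$ are ideal polyhedra, and each splits into two octahedra along $p_1p_2p_3$. The faces $A_i$ are perpendicular to the top. Thus in the upper half space we may take $t_1=\sqrt{-1}$, $t_2=0$, $t_3=\infty$ and
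\begin{equation}\label{coords}
p_1=e^{u_1},\qquad p_2=\sqrt{-1}+e^{-u_2},\qquad p_3=(e^{u_3}-\sqrt{-1})^{-1},
\end{equation}
with $u_i$ real. The port $\Pi_3$ lies over the segment $p_1p_2$. This gives the case $k=3$ of
\begin{equation}\label{tan}
\tan x_k=e^{u_i}-e^{-u_j},
\end{equation}
and the rotation $z\mapsto\sqrt{-1}+1/z$ gives the others. These equations determine $u$ as an analytic function of $x$ near $0$. The lower octahedron is the mirror image of the upper one for the parameter $-x$. Hence a point of $Y$ is a smooth function of $x$, so $x$ is a coordinate system on $Y$.

Now suppose all $\xi_w<1$. In the projective model our half spaces bound a small perturbation of $P_0$, so we need only see how each vertex $w$ splits. Let $n,n'$ be its white normals. The point represented by $n+n'$ lies on both shaded planes. It violates both inequalities $\langle\cdot,n\rangle\le0$ and $\langle\cdot,n'\rangle\le0$, because $1-\xi_w>0$. Along the line where the shaded planes meet, one of these two functions increases while the other decreases, since this is so for $P_0$. Therefore the line misses the polyhedron, and $w$ becomes an edge between the white faces. The Gram matrix at either end of this edge is positive definite, so the ends lie in $\HH^3$.
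\end{proof}

Suppose the four corners of $\Pi_k$ have the same parameter $\xi_w<1$. Then its four face angles have a common value $\phi$, where $\cos\phi=(\xi_w-\sin^2x_k)/\cos^2x_k$. The reflections exchanging opposite white planes divide $\Pi_k$ into four congruent Lambert quadrilaterals. Let $\ell^\pm$ be the length of the two sides with dihedral angle $\pi/2\pm x_k$, let $2d^\pm$ be the distance between these two sides, and put $y_k=\ell^+-\ell^-$. By \cite[Theorem 2.3.1]{Bu},
\begin{equation}\label{port}
\tanh\frac{\ell^+}2\tanh\frac{\ell^-}2=\cos\phi,\qquad
e^{y_k/2}=\frac{\cosh d^-+\cosh d^+\sinh d^-}{\cosh d^++\cosh d^-\sinh d^+}.
\end{equation}
The first formula shows that, for given $\xi_w$, the port is determined by $|x_k|$ and $y_k$. The second shows that $y_k$ extends analytically to $\xi=\mathbf 1$. There $\sinh d^+\sinh d^-=1$, and $e^{y_k}=1/\sinh^2d^+$ is a cross ratio:
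\begin{equation}\label{cross}
e^{y_k}=\frac{|t_k-p_j|\,|t_k'-p_i|}{|t_k-p_i|\,|t_k'-p_j|}.
\end{equation}

\begin{defi}
Let $m$ be a large integer. An {\em ordinary block} is a polyhedron $P(\xi,x)$ with all $\theta_w=\pi/m$. A {\em source} is one with $x_1=x_2=0$, with angle $\pi/(2m)$ at $t_2$, and with all other $\theta_w=\pi/m$. We write their volumes as
$$V_0-E(x_1,x_2,x_3)\quad\text{and}\quad V_1-F(x_3),$$
where $E(0)=0$ and $F(0)=0$, and call $E$ and $F$ their {\em energies}.
\end{defi}

By the Schl\"afli formula,
\begin{equation}\label{schlafli}
\partial E/\partial x_k=y_k,\qquad F'=y_3.
\end{equation}

\begin{prop}\label{energy}
\begin{enumerate}
\item[(i)] $E$ is symmetric in its three variables, and $E(-x)=E(x)$.
\item[(ii)] As $m\to\infty$, the functions $E$ and $F$ converge with all derivatives, on a fixed neighbourhood of $0$, to $E_\infty$ and $E_\infty(0,0,\cdot)$, where
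$$E_\infty=\frac32\sum_a x_a^2-\sum_{a<b}x_ax_b+E_4+O(|x|^6),$$
$$24E_4=\frac{21}4\sum_a x_a^4-7\sum_{a\ne b}x_a^3x_b+\frac{15}2\sum_{a<b}x_a^2x_b^2+3x_1x_2x_3\sum_a x_a.$$
\item[(iii)] $F'(0)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The symmetries of $P_0$ act on the parameters by cyclic permutations, by $x\mapsto-x$, and by $x\mapsto-(x_2,x_1,x_3)$. Now use the uniqueness in Lemma \ref{exist}.

(ii) The convergence follows from (\ref{schlafli}) and the analyticity of $y_k$, so it remains to compute $y_3$ when $\xi=\mathbf 1$. From (\ref{coords}) and (\ref{tan}),
$$\frac{|t_3-p_2|\,|p_1-p_3|}{|t_3-p_1|\,|p_2-p_3|}=e^{u_1+u_2-u_3}\,\frac{\cos x_1}{\cos x_2}.$$
Dividing by the same cross ratio for the lower octahedron and using (\ref{cross}), we get $y_3=2(\rho_1+\rho_2-\rho_3)$, where $\rho_i$ is the odd part of the function $u_i(x)$.

Put $T_k=\tan x_k$. Eliminating $u_j$ and $u_k$ from (\ref{tan}) gives
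$$(1+T_iT_j)e^{u_i}-(1+T_iT_k)e^{-u_i}=T_j+T_k-T_i+T_1T_2T_3.$$
The coefficients on the left are even in $x$, and the right side is odd. Hence
$$2\sinh\rho_i=\frac{\sin(x_j+x_k-x_i)}{\sqrt{\cos x_j\cos x_k\cos(x_i-x_j)\cos(x_i-x_k)}}.$$
With $w=x_j+x_k-x_i$ and $S=x_j^2+x_k^2+(x_i-x_j)^2+(x_i-x_k)^2$, this gives $2\rho_i=w+w(6S-5w^2)/24+O(|x|^5)$. Therefore
\begin{align*}
y_3={}&3x_3-x_1-x_2+\tfrac1{24}\bigl(21x_3^3-21x_3^2(x_1+x_2)+15x_3(x_1^2+x_2^2)\\
&\quad+6x_1x_2x_3-7(x_1^3+x_2^3)+3x_1x_2(x_1+x_2)\bigr)+O(|x|^5),
\end{align*}
and (ii) follows by integration.

(iii) Consider the source with $x=0$, and put $\theta=\pi/m$. The edges at $p_1,p_2,p_3$ are the common perpendiculars of the pairs of ports, so they lie in one plane. This plane divides the dihedral angle at $p_i$ into an upper part $\psi_i$ and a lower part $\theta-\psi_i$. It cuts $\Pi_k$ along a diagonal into triangles with angles $(\psi_i,\psi_j,\theta_{t_k})$ and $(\theta-\psi_i,\theta-\psi_j,\theta)$. By the law of cosines, a side of an acute hyperbolic triangle is a strictly decreasing function of each angle.

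If $F'(0)=0$ then $\Pi_3$ is a regular quadrilateral, so $\psi_1=\psi_2=\theta/2$. Comparing the two triangles of $\Pi_1$ gives $\psi_3=\theta/2$. Comparing those of $\Pi_2$ then gives $\theta_{t_2}=\theta$, which is false.
\end{proof}

We now fix some constants for the rest of the paper. Put $\epsilon=10^{-3}$ and $\gamma=F'(0)$. Choose $\delta>0$ small, and then $m$ large, so that $0<|\gamma|\le\delta/4$ and
\begin{equation}\label{hess}
|\partial_a^2E-3|\le\epsilon,\qquad|\partial_a\partial_bE+1|\le\epsilon\quad(a\ne b),\qquad|F''-3|\le\epsilon
\end{equation}
whenever all variables lie in $[-\delta,\delta]$. We also take $m$ large enough for Lemma \ref{coupler} below.

\section{Networks of polyhedra and their manifold covers}\label{sec.net}

\begin{defi}
A {\em network} is a finite set of ordinary blocks and sources, together with some disjoint pairs of ports, called {\em joints}. The two ports of a joint belong to different blocks, and only the port $\Pi_3$ of a source may be used. Each joint $e$ has a sign and a variable $x_e\in[-\delta,\delta]$. Its two ports have parameters $x_e,x_e$ if it is positive, and $x_e,-x_e$ if it is negative.

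Some other ports may be declared {\em terminals}, with variables of their own in $[-\delta,\delta]$. All remaining ports are {\em grounded}, that is, they have parameter $0$. The {\em energy} $\En$ of the network is the sum of the energies of its blocks. Joints are positive unless we say otherwise.
\end{defi}

\begin{lem}\label{equil}
The Hessian of $\En$ is positive definite. For any values of the terminals, $\En$ has its minimum at a unique interior point of the cube of joint variables. If there are no terminals, the Hessian is at least the identity, and all $|x_e|\le2|\gamma|$ at the minimum.
\end{lem}

\begin{proof}
By (\ref{hess}), the row of the Hessian belonging to a joint has diagonal entry at least $6-2\epsilon$, and its other entries have absolute sum at most $4+4\epsilon$. For a terminal these bounds are halved. This gives the statements about the Hessian. Also $|\partial_e\En(0)|\le2|\gamma|$. So if $|x_e|>2|\gamma|$ and no variable has larger absolute value, then $\partial_e\En$ has the sign of $x_e$. This cannot happen at the minimum.
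\end{proof}

We call the minimum point the {\em equilibrium}. The minimum value is an analytic function of the terminals with positive definite Hessian, called the {\em reduced energy}. We will use two standard facts about functions whose Hessian is at least the identity. This property survives minimization over some of the variables, and the distance from any point to the minimum is at most the norm of the gradient at that point.

\begin{prop}\label{glue}
Take a network without terminals, having $n_0$ ordinary blocks and $n_1$ sources. At equilibrium, its blocks can be glued along the joints to form a compact hyperbolic manifold with convex polyhedral boundary. Its dihedral angles belong to $\{\pi/2,\pi/m,\pi/(2m)\}$, and its volume is
$$n_0V_0+n_1V_1-\min\En.$$
\end{prop}

\begin{proof}
Let $y,y'$ be the values of $y_k$ at the two ports of $e$. By (\ref{schlafli}), the equation $\partial_e\En=0$ says that $y'=-y$ if $e$ is positive, and $y'=y$ if $e$ is negative. In either case (\ref{port}) gives an isometry between the ports taking the sides with dihedral angle $\pi/2\pm x_e$ to the sides with dihedral angle $\pi/2\mp x_e$. After gluing, the four white faces and the edges between them continue geodesically across the joint. The shaded faces of a block are disjoint, and those left unglued are perpendicular to their neighbours.
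\end{proof}

The tops and bottoms of ordinary blocks are all congruent, and are perpendicular to their neighbours. In the networks we use, each component contains an ordinary block. So we can glue the components together in a row along such triangles, without changing the volume or the list of angles. We call the resulting connected manifold $X$ a {\em realization} of the network. Mirroring its faces makes $X$ a compact hyperbolic orbifold.

\begin{prop}\label{cover}
For each $r>0$ there is an integer $D$ with the following property. Every realization $X$ whose underlying manifold is not simply connected has an orbifold cover of degree exactly $D$ that is a closed orientable manifold of injectivity radius at least $r$. This cover is a composition of two regular covers.
\end{prop}

\begin{proof}
Let $\pi_1X$ be the fundamental group of the underlying manifold. The universal cover $\tilde X$ is a convex Coxeter polyhedron in $\HH^3$. Its blocks are the vertices of a tree of valence at most 5, on which $\pi_1X$ acts freely. The orbifold group is $\Gamma=W\rtimes\pi_1X$, where $W$ is the Coxeter group generated by the reflections in the faces of $\tilde X$. We will map $\Gamma$ to two residually finite groups that do not depend on $X$.

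The images of the blocks tile $\HH^3$, and their shapes lie in a compact family. So there is $R=R(r)$ such that any two tiles at distance at most $2r$ are connected by a chain of tiles crossing at most $R$ faces. For a block $B$ of $\tilde X$, let $S_B$ be the set of faces of $\tilde X$ that contain a face of some block within $R$ steps of $B$ in the tree. Then $|S_B|\le q$ for some $q=q(r)$.

Suppose $g\in\Gamma\setminus\{1\}$ moves a point by less than $2r$. After conjugation, this point lies in a block $B$ of $\tilde X$. Folding a chain from $B$ to $gB$ back into $\tilde X$ gives
\begin{equation}\label{short}
g=wg',
\end{equation}
where $w$ is a product of at most $R$ reflections in faces of $S_B$, and $g'\in\pi_1X$ moves $B$ at most $R$ steps.

The quotient of the tree has no loops, so we can colour its edges with nine colours so that adjacent edges differ. Reading the colours along paths maps $\pi_1X$, and hence $\Gamma$, to the free product $G_1$ of nine copies of $\Z/2$. If $g'\ne1$ in (\ref{short}), the image of $g$ is conjugate to a nonempty reduced word of length at most $R$.

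For the case $g'=1$ we represent faces by finite sets, as in \cite{HL}. Let $\Omega$ be a set of $3q^2$ points. Let $W'$ be the Coxeter group with one generator for each subset of size $3q$. The product of two distinct generators has order $2$, $m$ or $2m$ if the subsets share exactly $1$, $2$ or $3$ points respectively, and infinite order otherwise.

Call a map from a set of faces to these subsets {\em admissible} if it preserves the orders of products, sends non-adjacent faces to disjoint subsets, and uses no point three times. Any set of at most $q$ faces has an admissible map: give each adjacent pair its own points, and fill up each subset with private points. Two admissible maps on the same set differ by a permutation of $\Omega$.

Choose admissible maps $\iota_B$ on the sets $S_B$. For adjacent blocks choose $h_{BB'}=h_{B'B}^{-1}\in\Sym(\Omega)$ with $h_{BB'}\iota_{B'}=\iota_B$ on $S_B\cap S_{B'}$. Make these choices invariant under $\pi_1X$. Let $h_B$ be the product of the permutations along the path from a base block $B_0$ to $B$. The blocks $B$ for which $S_B$ contains a given face form a subtree, so the maps $h_B\iota_B$ agree on overlaps. Since $h_{g'B}=h_{g'B_0}h_B$, these maps and $g'\mapsto h_{g'B_0}$ define a homomorphism
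$$\Gamma\to G_2=W'\rtimes\Sym(\Omega).$$
It is injective on the subgroup generated by the reflections in each $S_B$, because a subset of Coxeter generators generates the Coxeter group with the restricted matrix (see \cite[Chapter 4]{Da}). So if $g'=1$, the image of $g$ is a nontrivial word of length at most $R$ in $W'$.

Both $G_1$ and $G_2$ are finitely generated linear groups, hence residually finite. Choose finite quotients $\bar G_1,\bar G_2$ in which all nontrivial words of length at most $R$ survive, and put $D=2|\bar G_1||\bar G_2|$. Let $\Gamma_1$ be the group of orientation preserving elements of $\Gamma$ that die in both quotients. It is normal, its index $D_1$ divides $D$, and its nontrivial elements move every point by at least $2r$. Finally, $\Gamma_1$ maps onto a finite index subgroup of the nontrivial free group $\pi_1X$, hence onto $\Z$. So we may pass to a cyclic cover of degree $D/D_1$.
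\end{proof}

\section{Couplers and bridges}\label{sec.bridge}

A {\em coupler} consists of two ordinary blocks connected by one positive joint and one negative joint. The two remaining ports are terminals. Its reduced energy is
$$K(z,d)=\min_{x_1,x_2}\bigl(E(z,x_1,x_2)+E(d,x_1,-x_2)\bigr).$$
We put $K_0(d)=K(0,d)$. The next lemma says that neither terminal can move the other away from $0$, but each changes the stiffness of the other.

\begin{lem}\label{coupler}
The function $K$ is even in each variable, and $|K_0''-8/3|\le3\epsilon$. If $m$ is large, then
$$K(z,d)=K(z,0)+K_0(d)+z^2d^2\bigl(\kappa+O(z^2+d^2)\bigr)\quad\text{with }\kappa>0.$$
\end{lem}

\begin{proof}
By Proposition \ref{energy}(i), exchanging $x_1$ and $x_2$ has the same effect as changing the sign of $d$. So $K$ is even in $d$, and hence also in $z$. The estimate for $K_0''$ follows from (\ref{hess}) by taking a Schur complement, which equals $3-1/6-1/6$ for the unperturbed Hessian.

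It suffices to find $\kappa$ for $E_\infty$. To first order, the equilibrium is $x_1=(z+d)/6$, $x_2=(z-d)/6$. There are no cubic terms, so the quartic part of $K$ is
$$6^{-4}\bigl(E_4(6z,z+d,z-d)+E_4(6d,d+z,d-z)\bigr).$$
The coefficient of $z^2d^2$ in $24E_4(6z,z+d,z-d)$ is
$$\tfrac{21}4\cdot12-7\cdot36+\tfrac{15}2\cdot70-3\cdot48=192.$$
Hence $\kappa\to2\cdot8/6^4=1/81$ as $m\to\infty$.
\end{proof}

A {\em bridge} consists of a ring of six ordinary blocks, with exactly one negative joint, and four couplers attached to it. It has terminals $s,t,b,d,d'$. After minimizing inside the couplers, its energy is
\begin{align*}
&E(s,e_5,e_0)+E(z_1,e_0,e_1)+E(z_2,e_1,e_2)\\
&\quad+E(t,e_2,-e_3)+E(z_4,e_3,e_4)+E(z_5,e_4,e_5)\\
&\quad+K(z_1,d)+K(z_2,b)+K(z_4,0)+K(z_5,d'),
\end{align*}
where the $e_i$ and $z_i$ are joint variables. Write its reduced energy as
$$U(s,t,b,d,d')+K_0(b)+K_0(d)+K_0(d').$$

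\begin{lem}\label{bridge}
The function $U$ is even in each of $b,d,d'$ and in the pair $(s,t)$, and it vanishes when $s=t=0$. Its Taylor terms of degree two in $(s,t)$ and degree at most two in $(b,d,d')$ are
$$\tfrac12(as^2+a't^2)+\kappa\bigl(b^2(\lambda_2s+\mu_2t)^2+d^2(\lambda_1s+\mu_1t)^2+d'^2(\lambda_1s-\mu_1t)^2\bigr),$$
where the constants $a,a',\lambda_i,\mu_i$ are all positive.
\end{lem}

\begin{proof}
The evenness follows from that of $E$ and $K$. When $s=t=0$, uniqueness of the equilibrium forces all $e_i$ and $z_i$ to vanish, so $U=0$.

Let $b=d=d'=0$. The energy is then invariant under the reflection
$$e_i\leftrightarrow e_{5-i},\qquad z_i\leftrightarrow z_{6-i},\qquad t\mapsto-t.$$
So there is no $st$ term, and $a,a'>0$ by Lemma \ref{equil}.

The linearized equilibrium for $(s,t)=(1,0)$ satisfies $e_{5-i}=e_i$ and $z_{6-i}=z_i$. For $(s,t)=(0,1)$ it satisfies $e_{5-i}=-e_i$ and $z_{6-i}=-z_i$. In both cases we are left with a linear system for $e_0,e_1,e_2,z_1,z_2$. Its matrix is irreducible and strictly diagonally dominant, with positive diagonal and nonpositive entries elsewhere. Its right side is nonnegative and nonzero. Hence its solution is positive.

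Thus, to first order, $z_i=\lambda_is+\mu_it$ and $z_{6-i}=\lambda_is-\mu_it$ for $i=1,2$, with $\lambda_i,\mu_i>0$. The derivative of a minimum with respect to a parameter is the partial derivative at the minimum point. Applying this to the parameters $b^2,d^2,d'^2$ gives the remaining terms.
\end{proof}

\section{Paths and trees}\label{sec.tree}

Here we produce small signals whose sizes we can control. Consider a tree of ordinary blocks with positive joints. At some of its free ports, the {\em outputs}, we attach couplers by their $d$-terminals. We ground the $z$-terminals, so each coupler contributes $K_0$ to the energy. At some other ports, the {\em inputs}, we attach either a source or an ordinary block with its other two ports grounded.

To interpolate between these two choices at an input $f$, we use the energy $(1-\tau_f)E(0,0,x_f)+\tau_fF(x_f)$, where $0\le\tau_f\le1$. Lemma \ref{equil} still applies, and the equilibrium is $0$ when all $\tau_f=0$. Let $G$ be the inverse of the Hessian at equilibrium. Differentiating the equilibrium equations gives
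\begin{equation}\label{vary}
\frac{\partial x_e}{\partial\tau_f}=-G(e,f)\bigl(F'(x_f)-\partial_3E(0,0,x_f)\bigr).
\end{equation}
The last factor lies between $\gamma/2$ and $2\gamma$, by (\ref{hess}) and the bound $|x_f|\le2|\gamma|$.

The Neumann series expresses $G(e,f)$ as a sum over walks from $e$ to $f$, where each step goes to another joint of the same block. A step from $e$ to $e'$ contributes the factor $-\partial_e\partial_{e'}\En/\partial_e^2\En$, and the endpoint contributes $1/\partial_f^2\En$. Each factor is within a ratio $1.01$ of a nominal value, which is $3/17$ if the joint in the denominator is an output and $1/6$ otherwise. The factors for the steps leaving any one joint have sum at most $0.7$. Hence
\begin{equation}\label{green}
G(e,f)\ge7^{-1-\operatorname{dist}(e,f)},\qquad\sum_{\operatorname{dist}(e,f)\ge L}G(e,f)\le0.7^L.
\end{equation}
In fact all the walks from $e$ of length at least $L$ contribute at most $0.7^L$.

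A {\em path of length $L$} is a source followed by a row of $L$ ordinary blocks, the last of which has one terminal $s$. Let $H_L(s)$ be its reduced energy, and put $\sigma_L=|H_L'(0)|$.

\begin{lem}\label{path}
We have $0\le H_L''\le4$, and $c\,7^{-L}\le\sigma_L\le C\,0.7^L$ for constants $c,C>0$. Joining the terminal to a further ordinary block, instead of grounding it, lowers the minimum energy by an amount $\asymp\sigma_L^2$.
\end{lem}

\begin{proof}
The bounds on $H_L''$ follow from Lemma \ref{equil} and (\ref{hess}). By (\ref{hess}) again, $\sigma_L\asymp|x_e|$, where $e$ is the last joint and $x$ is the equilibrium for $s=0$. Now integrate (\ref{vary}) and use (\ref{green}). For the last statement, the second derivative of $H_L(s)+E(0,0,s)$ lies between $2$ and $8$, and its first derivative at $0$ is $\pm\sigma_L$.
\end{proof}

Next take two complete binary trees, each with $h$ levels of ordinary blocks, and join them at their roots. Use the $2^h$ free ports on one side as inputs and the $2^h$ on the other side as outputs. Let $T(h,q)$ be this network with sources at the first $q$ inputs. By symmetry, all its outputs have the same value $\varphi_h(q)$ at equilibrium. Put $\zeta_h=|\varphi_h(2^h)|$.

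\begin{lem}\label{tree}
For large $h$ we have $2^{-5h}\le\zeta_h\le2^{-h}$. As $q$ runs from $0$ to $2^h$, the number $|\varphi_h(q)|$ increases from $0$ to $\zeta_h$ in steps of size at most $2^{-h/2}\zeta_h$.
\end{lem}

\begin{proof}
Fix an output $e$. Every input is at distance $2h$ from $e$. By (\ref{vary}) and (\ref{green}), all the steps $\varphi_h(q+1)-\varphi_h(q)$ have the same sign, and
$$2^{h-1}|\gamma|\,7^{-2h-1}\le\zeta_h\le2|\gamma|\,0.49^h.$$
This gives the first statement.

Since $0.7^{12}<1/49$, the walks of length more than $12h$ contribute less than half of $G(e,f)$ for each input $f$. An automorphism of the tree fixing $e$ matches the walks to one input with the walks to any other, and preserves the nominal factors. So the numbers $G(e,f)$, for all inputs $f$ and all $\tau$, are within a ratio $2\cdot1.01^{24h+2}$ of each other. The $2^h$ steps are therefore within a ratio $8\cdot1.01^{24h+2}\le2^{h/2}$ of each other, and their sizes add up to $\zeta_h$.
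\end{proof}

\section{Construction of manifolds with nearly prescribed volume}\label{sec.main}

We are now ready for the main theorem.

\begin{thm}\label{main}
For every $r>0$ there is $c>0$ such that, for every sufficiently large real number $V$, there is a volume $v$ with
$$|v-V|\le V^{-cV}\quad\text{and}\quad N_r(v)\ge V^{cV}.$$
\end{thm}

We first build the part of the network that controls the small digits. Let $n$ be a large integer, and let $h$ be the largest multiple of $100$ with $2^h\le n^{1/1000}$. Put
$$J=2^{h/2},\qquad\zeta=\zeta_h,\qquad\beta=\zeta_{h/100},\qquad\sigma=\sigma_{14h}.$$
Lemmas \ref{path} and \ref{tree} give
\begin{equation}\label{sizes}
2^{-5h}\le\zeta\le2^{-h},\qquad2^{-h/20}\le\beta\le2^{-h/100},\qquad2^{-40h}\le\sigma\le2^{-7h}.
\end{equation}
In particular, as $n\to\infty$,
\begin{equation}\label{order}
\sigma\le\zeta/J,\qquad\zeta=o(\beta),\qquad1/J=o(\beta^4).
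\end{equation}
For $0\le i\le J$, Lemma \ref{tree} provides $q_i$ with $\varphi_h(q_i)^2=\zeta^2(i+O(1))/J$. We say that the outputs of $T(h,q_i)$ have {\em type} $i$.

Let $\Lambda$ be a large constant, to be chosen below. The {\em table} is a disjoint union of trees which provide:
\begin{enumerate}
\item[(a)] at least $\Lambda n/J$ outputs of each type, called {\em digits};
\item[(b)] at least $2n$ further outputs of type $J/2$, called {\em spares};
\item[(c)] at least $n$ outputs of copies of $T(h/100,2^{h/100})$, which have absolute value $\beta$.
\end{enumerate}
The size of each tree is proportional to its number of outputs, and $J2^h\le n$. So the table needs only $O(\Lambda n)$ blocks.

Arrange $n$ bridges in a row. Join the terminal $s$ of the first to a path of length $14h$, join the terminal $t$ of each to the terminal $s$ of the next, and ground the last $t$. Let $s_j$ be the variable at the terminal $s$ of the $j$th bridge, and put $s_{n+1}=0$.

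For the three couplers of each bridge that carry $b,d,d'$ we use couplers of the table, whose $z$-terminals are now joined to the ring instead of being grounded. For $b$ we take an output in (c), chosen once and for all. A {\em wiring} $\omega$ is a choice of $2n$ distinct digits or spares to serve as the terminals $d,d'$ of the $n$ bridges. The numbers of blocks of each kind do not depend on $\omega$.

After minimizing inside the path, the bridges and the couplers, the energy is
\begin{equation}\label{total}
\En_\omega=\mathcal T(x)+H_{14h}(s_1)+\sum_{j=1}^nU(s_j,s_{j+1},b_j,d_j,d_j').
\end{equation}
Here $\mathcal T(x)$ is the energy of the table by itself, including $K_0$ at every output, and $b_j,d_j,d_j'$ are the coordinates of $x$ selected by $\omega$. The Hessian of $\En_\omega$ is at least the identity. Fix a wiring $\omega_0$ that uses only spares.

\begin{prop}\label{tune}
If $\Lambda$ is large enough, the following holds for all large $n$. For each real number $\tau$ with $|\min\En_{\omega_0}-\tau|\le2^{-91h}$ there is a wiring $\omega$ with
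$$|\min\En_\omega-\tau|\le2^{-hn/30}.$$
\end{prop}

The proof rests on two lemmas. In these lemmas and in the proof, all estimates are uniform in $j$ and $\omega$, and the implied constants do not depend on $\Lambda$.

\begin{lem}\label{scales}
At the equilibrium of $\En_\omega$, each output is within $\sigma$ of its value in the table by itself. Moreover $|s_1|\asymp\sigma$, and $|s_{j+1}|\asymp\beta^2|s_j|$ for $1\le j<n$.
\end{lem}

\begin{proof}
Let $x^0$ be the minimum of $\mathcal T$. By Lemma \ref{bridge}, the gradient of $\En_\omega$ at $x=x^0$, $s=0$ has norm $\sigma$. So the equilibrium is within distance $\sigma$ of this point. In particular $b_j^2=(1+o(1))\beta^2$, the variables $d_j,d_j'$ are $O(\zeta)$, and $|s_j|\le\sigma$.

Put $\nu=2\kappa\lambda_2\mu_2>0$. In this range Lemma \ref{bridge} gives
$$\partial_tU=(a'+o(1))\,t+\bigl(\nu b^2+O(b^4+d^2+d'^2+s^2)\bigr)s.$$
By (\ref{order}), the coefficient of $s$ is $(\nu+o(1))\beta^2$. There is a similar formula for $\partial_sU$. So for $2\le j\le n$ the equilibrium equation at $s_j$ reads
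$$(a+a'+o(1))s_j+(\nu+o(1))\beta^2s_{j-1}+(\nu+o(1))\beta^2s_{j+1}=0.$$
Downward induction from $s_{n+1}=0$ gives
$$s_j=-\Bigl(\frac{\nu}{a+a'}+o(1)\Bigr)\beta^2s_{j-1}.$$
The equation at $s_1$ is then $H_{14h}'(s_1)+(a+o(1))s_1=0$. Hence $|s_1|\asymp\sigma$ by Lemma \ref{path}.
\end{proof}

Define $w_j(\omega)=\kappa\lambda_1^2\zeta^2s_j^2$, where $s_j$ is taken at the equilibrium of $\En_\omega$. This is the scale at which the $j$th bridge acts on the volume.

\begin{lem}\label{rewire}
Let $\omega'$ be obtained from $\omega$ by replacing one output of type $i$ at the $j$th bridge with an unused output of type $i'$. Then $w_j(\omega')=(1+o(1))w_j(\omega)$, and
$$\min\En_{\omega'}-\min\En_\omega=(1+o(1))\,w_j(\omega)\,\frac{i'-i+O(1)}J.$$
\end{lem}

\begin{proof}
Let $e$ and $e'$ be the old and the new output. Only one term of (\ref{total}) changes. By Lemma \ref{bridge},
\begin{equation}\label{diff}
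\En_{\omega'}-\En_\omega=(x_{e'}^2-x_e^2)\,\Psi,
\end{equation}
where $\Psi$ is an analytic function of the variables at this bridge and of $x_{e'}$. Each monomial of $\Psi$ has degree at least two in $(s_j,s_{j+1})$, and its quadratic part is $\kappa(\lambda_1s_j\pm\mu_1s_{j+1})^2$.

So at the equilibrium of $\En_\omega$, the gradient of $\En_{\omega'}$ has norm $O(\zeta^2|s_j|+\zeta s_j^2)=O(\zeta^2|s_j|)$. The two equilibria are within this distance of each other, which proves the first statement.

The difference of the two minima lies between the values of (\ref{diff}) at the two equilibria. At both of them $\Psi=(1+o(1))\kappa\lambda_1^2s_j^2$ and $x_{e'}^2-x_e^2=\zeta^2(i'-i+O(1))/J$, by Lemma \ref{scales} and (\ref{order}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{tune}]
We replace the spares by digits, one bridge at a time. Suppose that $\omega_{j-1}$ uses spares at bridges $j,\dots,n$, that it leaves at least two digits of every type unused, and that
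\begin{equation}\label{induct}
|\min\En_{\omega_{j-1}}-\tau|\le w_j(\omega_{j-1})/10.
\end{equation}
This holds for $j=1$, since $w_1\asymp\zeta^2\sigma^2\ge2^{-90h}$.

Select two unused digits of each type. Let $\omega(i,i')$ be obtained from $\omega_{j-1}$ by using, at the $j$th bridge, the first digit of type $i$ for $d$ and the second digit of type $i'$ for $d'$. Put
$$\Phi(i,i')=J\,\frac{\min\En_{\omega(i,i')}-\tau}{w_j(\omega_{j-1})}.$$
By Lemma \ref{rewire}, $|\Phi(J/2,J/2)|\le J/10+O(1)$, and changing either argument by $p$ changes $\Phi$ by $(1+o(1))p+O(1)$. So if $J/4\le i\le3J/4$, then $\Phi(i,0)<0<\Phi(i,J)$, and there is $f(i)$ with $\Phi(i,f(i))=O(1)$. The same estimate shows that $f$ takes each value only $O(1)$ times.

Call a type {\em scarce} if fewer than four of its digits are unused. At most $2n$ digits have been used, so at most $3J/\Lambda$ types are scarce. Hence only $O(J/\Lambda)$ values of $i$ have $i$ or $f(i)$ scarce. We fix $\Lambda$ so that this number is less than $J/2$. Choose any other $i$ in $[J/4,3J/4]$, and put $\omega_j=\omega(i,f(i))$.

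Every type still has two unused digits, and
$$|\min\En_{\omega_j}-\tau|=O(w_j(\omega_j)/J).$$
If $j<n$, then $w_{j+1}(\omega_j)\asymp\beta^4w_j(\omega_j)$ by Lemma \ref{scales}. Since $1/J=o(\beta^4)$, this gives (\ref{induct}) for $j+1$. After $n$ steps the error is at most $(C\beta^4)^{n-1}$ for a constant $C$, which is less than $2^{-hn/30}$ by (\ref{sizes}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D$ be given by Proposition \ref{cover}. We construct a network, in three parts, whose volume is very close to $V/D$.

The first part is the network above, with the wiring $\omega_0$ for the moment. Its volume is at most $C_1n$ for a constant $C_1$, and we take $n=\lfloor V/(2C_1D)\rfloor$.

For the second part, let $\eta$ be the gain in volume when a grounded path of length $92h$ and an isolated ordinary block are joined together. By Lemma \ref{path},
$$2^{-520h}\le\eta\le2^{-91h}.$$
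Take $\lceil2V_0/\eta\rceil$ such paths, and as many isolated blocks. Their total volume is $O(n^{0.52}\log n)$.

The third part consists of $p$ ordinary blocks, joined according to a connected trivalent graph $\mathcal G$ without loops. It has no sources, so its equilibrium is $0$ and its volume is $pV_0$, whatever $\mathcal G$ is. Choose the even number $p$ so that the total volume lies in $(V/D-2V_0,V/D]$. Then $p\asymp V$.

By joining a suitable number of the pairs in the second part, we bring the total volume within $\eta$ of $V/D$. By Propositions \ref{glue} and \ref{tune}, a change of wiring then brings it within $2^{-hn/30}$ of $V/D$. A realization is not simply connected, since the bridges contain cycles. So Proposition \ref{cover} gives a closed orientable manifold $M_{\mathcal G}$ of injectivity radius at least $r$. Its volume $v$ does not depend on $\mathcal G$, and
$$|v-V|\le D\,2^{-hn/30}\le V^{-cV},$$
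because $h\asymp\log V$ and $n\asymp V$.

It remains to distinguish these manifolds. The ports in the third part are congruent regular quadrilaterals, perpendicular to their neighbours, so we may glue them by any isometries. We match the corners $t_k$ with each other, and attach this part to the rest along one bottom triangle. Call the realization $X_{\mathcal G}$.

The unglued tops and bottoms are exactly the triangular faces of $X_{\mathcal G}$ with three right dihedral angles. Form a graph with these faces as vertices, and with an edge for each edge of $X_{\mathcal G}$ that runs from one of them to another. This graph is an isometry invariant with $O(V)$ components, and one component is $\mathcal G$. So each orbifold arises from $O(V)$ graphs, up to isomorphism.

The volumes of hyperbolic 3-orbifolds are bounded below, so a closed hyperbolic 3-manifold of volume at most $2V$ has $O(V)$ isometries. It therefore has $V^{O(1)}$ quotients by groups of order at most $D$. Applying this twice, we see that each manifold $M_{\mathcal G}$ arises from $V^{O(1)}$ graphs.

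Finally, take $\mathcal G$ to be a cycle of length $p$ together with a perfect matching of its vertices. There are $(p-1)(p-3)\cdots1$ matchings, and each isomorphism class occurs at most $3p\,2^p$ times. So there are at least $p^{p/3}$ classes when $p$ is large. After decreasing $c$, we obtain $N_r(v)\ge V^{cV}$.
\end{proof}

The sharpness of the theorem comes from the following known bound.

\begin{lem}\label{upper}
For each $\ell>0$ there is $C$ such that, for $V\ge2$, at most $V^{CV}$ orientable hyperbolic 3-manifolds, closed or cusped, have volume at most $V$ and no closed geodesic shorter than $\ell$.
\end{lem}

\begin{proof}
For a Margulis number less than $\ell$, the thin part consists of cusps. By a theorem of J{\o}rgensen and Thurston \cite[Theorem 1.1]{KR}, a compact core then has a triangulation with $O(V)$ tetrahedra. There are $V^{O(V)}$ such triangulations, and each determines the manifold by Mostow-Prasad rigidity.
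\end{proof}

\begin{cor}\label{distinct}
\begin{enumerate}
\item[(i)] For fixed $r>0$, the set $\{v:N_r(v)>0\}$ has $V^{\Theta(V)}$ elements below $V$, and its largest gap in $[V,V+1]$ has length $V^{-\Theta(V)}$.
\item[(ii)] The closed orientable hyperbolic 3-manifolds that can be triangulated with at most $t$ tetrahedra have $t^{\Theta(t)}$ different volumes.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{main} and Lemma \ref{upper}. For (ii), there are $t^{O(t)}$ triangulations. Conversely, by \cite[Theorem 1.1]{KR} there is $c>0$ such that every closed hyperbolic 3-manifold with injectivity radius at least $1$ and volume at most $ct$ has a triangulation with at most $t$ tetrahedra. Now apply (i).
\end{proof}

\section{Gaps in the set of all volumes}\label{sec.gaps}

We now allow short geodesics and cusps. Let $g(V)$ be the length of the longest open subinterval of $[V,V+1]$ on which $N$ vanishes.

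\begin{thm}\label{gaps}
There are constants $c,C>0$ such that, for all large $V$,
$$\exp(-e^{CV})\le g(V)\le\exp(-e^{cV}).$$
\end{thm}

As in \cite{HM}, let $Q$ denote the square of the length of a slope on a cusp torus of area $1$. We need the following consequence of the theory of cone deformations.

\begin{lem}\label{drill}
There are $\ell_0>0$ and $C_0\ge2$, with $C_0\ell_0\le1/2$, such that the following holds. Let $M$ be an orientable hyperbolic 3-manifold of finite volume whose shortest closed geodesic has length $\ell<\ell_0$. Then the complement $M'$ of this geodesic is hyperbolic, and
\begin{enumerate}
\item[(a)] the meridian of the new cusp has $Q\le C_0/\ell$;
\item[(b)] $0<\vol(M')-\vol(M)\le C_0\ell$;
\item[(c)] every closed geodesic of $M'$ has length at least $\ell/C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{HK1} and \cite[Corollary 6.13]{FPS}, $M'$ is hyperbolic and $Q=2\pi/\ell+O(1)$. By \cite[Theorem 5.12]{HK2}, filling this slope lowers the volume by $O(1/Q)$. Since $Q$ is large, a sufficiently short geodesic of $M'$ is isotopic in $M$ to a geodesic at most twice as long \cite[Section 7]{FPS}. The constants in all of these results are universal.
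\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
For the upper bound we imitate the greedy algorithm for Egyptian fractions. One component of the Borromean rings bounds a disk that meets the second component twice and misses the third. Let $V_B$ be the volume of the complement, and let $V_B-\Delta(p)$ be the volume after $(p,1)$ filling on the third component. By Neumann-Zagier \cite{NZ},
$$\Delta(p)=\alpha p^{-2}+O(p^{-3})$$
for some $\alpha>0$. We put $\Delta(\infty)=0$.

In each of these manifolds the punctured disk is isotopic to a non-separating totally geodesic thrice punctured sphere \cite{Ad1}. Cut $k$ of the manifolds along these spheres and glue them in a cycle. This gives a manifold of volume $kV_B-\sum_i\Delta(p_i)$, for any $p_1,\dots,p_k$ that are large or infinite.

Consecutive values of $\Delta$ differ by $O(p^{-3})$. So there is $\rho_0=\Delta(p_0)<1/e$ such that each $\rho\in[0,\rho_0]$ satisfies $0\le\rho-\Delta(p)\le\rho^{4/3}$ for some $p\ge p_0$. Take $k=\lceil V/V_B\rceil$. A bounded number $k_0$ of fillings with $p=p_0$ reduces the excess $kV_B-V$ to at most $\rho_0$. The remaining fillings reduce it to at most $\exp(-(4/3)^{k-k_0})$. As this applies to every large $V$, the upper bound follows.

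For the lower bound, we cover the volumes below $V+1$ by intervals of total length at most $1/2$, and count the intervals. Let $\vol(M)\le V+1$. Drill out a shortest geodesic repeatedly, as long as there is one of length less than $\ell_0$. A manifold with $k$ cusps has volume at least $k$ \cite{Ad2}, and each drilling adds at most $1/2$ to the volume. So the process stops after $k\le2V+2$ steps, at a manifold of volume at most $2V+2$.

Number the manifolds backwards, as $M_0,M_1,\dots,M_k=M$. For $j\ge1$ let $\ell_j$ be the length of the shortest geodesic of $M_j$, and put
$$Q_j=\lceil C_0/\ell_j\rceil,\qquad P_j=Q_1\cdots Q_j,\qquad P_0=1.$$
By Lemma \ref{drill}(c), $\ell_{j+1}\le C_0\ell_j$. Hence, by Lemma \ref{drill}(b),
\begin{equation}\label{tail}
0\le\vol(M_j)-\vol(M)\le e^{O(V)}/Q_{j+1}\qquad(0\le j<k).
\end{equation}

Two distinct slopes with $Q\le Q_j$ make an angle of at least $1/Q_j$, so each cusp has at most $\pi Q_j$ of them. Each $M_j$ has at most $2V+2$ cusps. By Lemmas \ref{upper} and \ref{drill}(a), a given list $(Q_1,\dots,Q_j)$ therefore leaves at most $V^{O(V)}P_j$ possibilities for $M_j$.

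Let $A\ge1$, and let $j\ge0$ be the first index such that $j=k$ or $Q_{j+1}>AP_j^3$. Then $P_{i+1}\le AP_i^4$ for $i<j$, so $P_j^3\le A^{4^{2V+2}}$. By (\ref{tail}), $\vol(M)$ lies in an interval of length $e^{O(V)}/(AP_j^3)$ with right endpoint $\vol(M_j)$.

The sum of $P_j^{-2}$ over all lists of at most $2V+2$ positive integers is $e^{O(V)}$. So there is a constant $C_2$, independent of $A$, such that these intervals have total length at most $V^{C_2V}/A$ and number at most $V^{C_2V}A^{4^{2V+2}}$. Take $A=2V^{C_2V}$. Then the intervals leave at least half of $[V,V+1]$ uncovered, and the uncovered set has at most $\exp(e^{O(V)})$ components. The longest component gives the lower bound.
\end{proof}

\section{Some open questions}\label{sec.open}

\begin{enumerate}
\item Is $N(v)\le v^{Cv}$ for all large $v$, with no condition on the injectivity radius?

\smallskip\noindent
Theorem \ref{main} shows that this order of growth is attained near every large number.

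\medskip
\item Compare the logarithm of the number of volumes in Corollary \ref{distinct}(i) with the logarithm of the number of manifolds in (\ref{count}). Does their ratio converge, and is the limit $1$?

\smallskip\noindent
Our results bound the ratio away from $0$. It measures how much of the information needed to specify a manifold is contained in its volume.

\medskip
\item Does $V^{-1}\log\log(1/g(V))$ converge?

\smallskip\noindent
The proof of Theorem \ref{gaps} suggests that the limit should be governed by the least possible volume per cusp of manifolds with many cusps.

\medskip
\item How many different volumes occur among the hyperbolic knots with at most $n$ crossings?

\medskip
\item In an odd dimension greater than three, how many different volumes below $V$ do hyperbolic manifolds have?

\smallskip\noindent
In even dimensions there are only $O(V)$, by the Gauss-Bonnet theorem.
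\end{enumerate}

\end{document}
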